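\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathfrak d}
\newcommand{\kk}{\mathbf k}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

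\title{Solvable dynamical Galois groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dynamical Galois group of a rational map over a number field, at a non-exceptional base point, is virtually solvable exactly when the map is a power, Chebyshev or CM Latt\`es map. For every map that is not a power, Chebyshev or Latt\`es map, the group satisfies no law and has infinite rank; in particular it is not a $p$-adic Lie group. The results are unconditional and hold at every such base point. The abelian case was the subject of the recently proved conjecture of Andrews--Petsche. We also obtain an analogue over global function fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $f\in K(x)$ have degree $d\ge2$, and let $\alpha\in\PP^1(K)$ be non-exceptional, so that its backward orbit $f^{-\infty}(\alpha)$ is infinite. We write $K_\infty(f,\alpha)=K(f^{-\infty}(\alpha))$ and $G_\infty(f,\alpha)=\Gal(K_\infty(f,\alpha)/K)$. We call $f$ \emph{special} if it is $\overline K$-conjugate to $x^{\pm d}$, to a signed Chebyshev polynomial $\pm T_d$, or to a Latt\`es map.

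One expects $G_\infty(f,\alpha)$ to be large unless $f$ is special. Andrews and Petsche \cite{AP} conjectured a first instance of this, now proved by Ferraguti--Pagano \cite{FP} and independently by Ji--Song--Xie \cite{JSX}.

\begin{theorem}[\cite{FP,JSX}]\label{thm:abelian}
The group $G_\infty(f,\alpha)$ is virtually abelian if and only if $f$ is a power, Chebyshev or CM Latt\`es map, up to conjugacy, and $\alpha$ is preperiodic.
\end{theorem}

This leaves open whether a non-special map can have a metabelian group, or a $p$-adic Lie group. Our main result settles both questions. Below, solvable means of finite derived length. A \emph{section} of a profinite group is a continuous quotient of a closed subgroup. The \emph{rank} is the supremum of the minimal numbers of topological generators of closed subgroups.

\begin{theorem}\label{thm:main}
Let $K$, $f$, $\alpha$ be as above.
\begin{enumerate}
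\item The following are equivalent: $G_\infty(f,\alpha)$ satisfies a non-trivial group law; it is virtually solvable; it is virtually metabelian; $f$ is $\overline K$-conjugate to $x^{\pm d}$, $\pm T_d$ or a CM Latt\`es map.
\item The following are equivalent: $G_\infty(f,\alpha)$ has finite rank; it is a section of $\GL_n(\widehat\Z)$ for some $n$; $f$ is special.
\end{enumerate}
\end{theorem}

Thus, if $f$ is not special, $K_\infty(f,\alpha)$ lies in no $p$-adic Lie extension of $K$, in no field obtained from $K$ by finitely many successive abelian extensions, and in the torsion field of no abelian variety. All of this follows from a single property.

\begin{definition}
A profinite group is \emph{wide} if there is a prime $\ell$ with the following property. For every non-trivial word $w$ in a free group and every $m\ge1$, the group has a section $Q_1\times\dots\times Q_m$, where the $Q_i$ are finite $\ell$-groups, none of which satisfies the law $w=1$.
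\end{definition}

\begin{theorem}\label{thm:wide}
If $f$ is not special and $\alpha$ is not exceptional, then $G_\infty(f,\alpha)$ is wide.
\end{theorem}

The proof has four steps, where PCF stands for post-critically finite:
\[
\text{Not wide}\implies\text{PCF}\implies\text{Growing different}\implies\text{Geometric inertia}\implies\text{Special}.
\]

For the first step, a map that is not PCF has infinitely many ramified primes \cite{Bridy}. We observe that their inertia groups act on boundedly many deep subtrees of the preimage tree. Elements with such small supports force wideness.

For a PCF map only finitely many primes ramify, and we work at just one of them. The product formula gives a finite place $v$ with negative Lyapunov exponent. In the second step we show that, for a positive proportion of the preimages $x$ of $\alpha$ at infinitely many levels, the different of $K_v(x)$ has large valuation and is almost entirely accounted for by the differential $dx$.

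The third step is the heart of the paper. If a cover of $\PP^1$ has a $K_v(x)$-point above such an $x$, then it has an analytic section on a disc around $x$ whose radius \emph{does not depend on the cover}. Hence the Galois group above $x$ contains the monodromy of that disc, which is non-trivial. Equidistribution on the Galois closures of the iterates of $f$ then moves the disc around. We obtain a positive proportion of the conjugates of a non-trivial element of the geometric iterated monodromy group.

In the fourth step we show that, if $f$ is not special, any closed subgroup containing that many conjugates is wide.

Theorem \ref{thm:abelian} was preceded by the reduction to PCF maps of Ferraguti--Ostafe--Zannier \cite{FOZ}, which our first step extends from abelian groups to groups that are not wide. Both proofs of Theorem \ref{thm:abelian} use non-archimedean equidistribution, as we do. They apply it to pairs $(x,\sigma x)$, where $\sigma$ satisfies a Frobenius-type congruence at all primes above $p$ simultaneously. The existence of such a $\sigma$ comes from commutativity. Those papers also treat abelian points of small height, and \cite{JSX} treats higher dimensions; we do not pursue these directions. Other results on the size of $G_\infty(f,\alpha)$ concern particular families or rely on conjectures; see \cite{BT,Pagano,LP}. The Galois groups of the iterates over global function fields are studied by Ferraguti--Ingram--Pagano \cite{FIP}, whose classification of the abelian ones was our starting point. We extend it to solvable groups in Theorem \ref{thm:ff}.

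Several ingredients have earlier sources. Wild ramification in iterated extensions is studied in \cite{AHM,HJ,Feiner}, and the link between negative Lyapunov exponents and inseparability in \cite{FRL25}. The use of differentials of local integers, and of approximate embeddings to measure ramification, follows Fontaine \cite{Fon82,Fon85}. The group theory uses an argument of Ab\'ert \cite{Abert}, the commutator technique for rigid stabilizers (compare \cite{Zheng}), and locally normal subgroups as in \cite{CRW}. Iterated monodromy groups of several families have been described in much more detail than we need; see \cite{Pink,HLW}.

\subsection{Layout of the paper}
Section \ref{sec:groups} contains the group theory. Sections \ref{sec:nonpcf}, \ref{sec:different}, \ref{sec:inertia} and \ref{sec:monodromy} carry out the four steps in order. Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:wide}. Section \ref{sec:ff} treats global function fields.

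\section{Small supports imply wide}\label{sec:groups}

In this section the order of every profinite group is divisible by only finitely many primes. This holds for closed groups of automorphisms of a $d$-ary rooted tree.

Let $G$ act continuously and faithfully on a non-empty profinite space $\Omega$. For a clopen set $V$, let $R(V)$ be the group of elements acting trivially outside $V$. The action is \emph{micro-supported} if $R(V)\ne1$ for all non-empty clopen $V$. In that case $\Omega$ has no isolated points and each such $R(V)$ is infinite. Consequently every open subgroup of $R(V)$ is micro-supported on $V$.

\begin{lemma}\label{lem:micro}
A profinite group with a micro-supported action is wide.
\end{lemma}

\begin{proof}
We first recall why such a group satisfies no law \cite{Abert}. Let $y_n\cdots y_1$ be a reduced word. We claim that the generators can be given values, and a point $x_0$ chosen, so that the points $x_i=y_i\cdots y_1x_0$, $0\le i\le n$, are distinct.

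By induction we may assume that $x_0,\dots,x_{n-1}$ are distinct and that $x_n=x_j$ for some $j<n$. Choose a clopen $V\ni x_0$ whose translates $V_i=y_i\cdots y_1V$ are pairwise disjoint, except for the pair $V_j,V_n$. If some point of $V$ has different images in $V_j$ and $V_n$, we are done. Otherwise, replace the value $g$ of $y_n$ by $gh$, where $1\ne h\in R(V_{n-1})$. Since the word is reduced, the first $n-1$ steps are unchanged on $V$. A point of $V$ whose image in $V_{n-1}$ is moved by $h$ now proves the claim.

For a non-empty clopen $V$, let $\Pi(V)$ be the set of primes for which $R(V)$ has an infinite Sylow subgroup. It is finite and non-empty, and it can only shrink when $V$ does. So there are $V_0$ and $\ell$ with $\ell\in\Pi(V)$ for all non-empty clopen $V\subseteq V_0$.

Let $S$ be a Sylow pro-$\ell$ subgroup of $G$. If $G_0$ is an open normal subgroup preserving $V$, then $R(V)\cap G_0$ is subnormal in $G$, so it meets $S$ in a Sylow subgroup. Hence $S\cap R(V)\neq1$ for all non-empty clopen $V\subseteq V_0$. Each of these groups is therefore micro-supported on $V$ and satisfies no law. For disjoint $V_1,\dots,V_m\subseteq V_0$, the product $\prod_i(S\cap R(V_i))$ has the required finite quotient.
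\end{proof}

\begin{lemma}\label{lem:conjugates}
Let $G$ have a micro-supported action, let $1\ne\tau\in G$, and let $H\subseteq G$ be a closed subgroup. If $\{g\in G: g\tau g^{-1}\in H\}$ has positive Haar measure, then $H$ is wide.
\end{lemma}

\begin{proof}
Choose a non-empty clopen $V$ with $\tau V\cap V=\emptyset$. By Fubini's theorem, after conjugating $H$ we have $\tau\in H$ and $r\tau r^{-1}\in H$ for all $r$ in a subset of $R(V)$ of positive measure. For such $r$, the element $r\cdot\tau r^{-1}\tau^{-1}\in H$ acts on $V$ as $r$ does. So the group induced on $V$ by its stabilizer in $H$ contains an open subgroup of $R(V)$. Apply Lemma \ref{lem:micro}.
\end{proof}

Let $G$ now be a closed group of automorphisms of a $d$-ary rooted tree $T$. We write $T_u$ for the subtree of descendants of a vertex $u$, and $[u]\subseteq\partial T$ for its set of ends. We write $\St(n)$ for the subgroup of $G$ fixing level $n$ pointwise.

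\begin{lemma}\label{lem:bounded}
Suppose that there is a constant $C$ with the following property. For every $n$ and every vertex $u$ of level $n$, some $g\in\St(n)$ acts non-trivially on $T_u$, and acts non-trivially on at most $C$ of the subtrees rooted at level $n$. Then $G$ is wide.
\end{lemma}

\begin{proof}
Let $G^u$ be the group induced on $[u]$ by the stabilizer of $u$. By Lemma \ref{lem:micro}, it suffices to show that some $G^u$ is micro-supported. Otherwise there are vertices $u_0,\dots,u_C$, each a proper descendant of the previous one, such that no non-trivial element of $G^{u_i}$ is supported in $[u_{i+1}]$. The element $g$ attached to $u_C$ fixes every $u_i$. It is therefore non-trivial on each of the $C+1$ disjoint sets $[u_C]$ and $[u_i]\setminus[u_{i+1}]$, $i<C$. This contradicts the hypothesis.
\end{proof}

\section{Not wide implies PCF}\label{sec:nonpcf}

We write $\cP=\bigcup_{n\ge1}f^n(\mathrm{Crit}\,f)$ for the post-critical set.

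\begin{remark}\label{rem:reduce}
Each of the following operations replaces $G_\infty(f,\alpha)$ by one of its sections: extending $K$ finitely, conjugating the pair over $K$, replacing $f$ by an iterate, and replacing $\alpha$ by a $K$-rational iterated preimage. So they are harmless when proving wideness. The infinite set $f^{-\infty}(\alpha)$ contains only finitely many periodic or post-critical points. We may therefore assume, and do so from now on, that $\alpha$ is neither periodic nor post-critical. Then $f^{-\infty}(\alpha)$ is the vertex set of a complete $d$-ary rooted tree.
\end{remark}

\begin{theorem}\label{thm:nonpcf}
Let $K$ be a number field, or a global function field of characteristic $p>d$. If $f$ is not PCF and $\alpha$ is not exceptional, then $G_\infty(f,\alpha)$ is wide.
\end{theorem}

\begin{proof}
Let $u$ be a vertex of level $n$. Since $f$ is not PCF, the extension $K(f^{-\infty}(u))/K(u)$ ramifies at infinitely many primes. This is \cite[Theorem 5]{Bridy} for number fields and \cite[Theorem 3.1]{FIP} for function fields. So we can choose a prime of $K_\infty(f,\alpha)$ and an element $g$ of its inertia group acting non-trivially on $T_u$. We choose the prime so that moreover:
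\begin{itemize}
\item $f$ has good reduction $\bar f$, and the residue characteristic exceeds $d$;
\item the points of $f^{-n}(\alpha)$ have distinct reductions;
\item $\bar f^i(\bar\alpha)\ne\bar\alpha$ for $1\le i\le n$.
\end{itemize}

Since $g$ acts trivially on reductions, $g\in\St(n)$. Let $\beta$ have level $n$. If $\bar\beta$ is not post-critical for $\bar f$, then each set $f^{-j}(\beta)$ injects into its reduction, so $g$ is trivial on $T_\beta$. It remains to count the post-critical points $z$ of $\bar f$ with $\bar f^n(z)=\bar\alpha$.

At most one of them is periodic. The orbit of each of the at most $2d-2$ critical points contains at most one non-periodic such $z$. Indeed, if $z$ and $\bar f^i(z)$ both qualify, with $i\geq1$, then $\bar f^i(\bar\alpha)=\bar\alpha$. So $i>n$, and $\bar f^i(z)=\bar f^{i-n}(\bar\alpha)$ is periodic. Thus Lemma \ref{lem:bounded} applies with $C=2d-1$.
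\end{proof}

\section{PCF implies growing different}\label{sec:different}

In this section and the next, $K$ is a number field and $f$ is PCF. We enlarge $K$ whenever necessary so that the critical points are $K$-rational. At a place $v$, we write $\|f'\|$ for the spherical derivative, $\dist$ for the chordal distance, and $\mu_v$ for the equilibrium measure. Our references for non-archimedean dynamics are \cite{BR,Ben}.

We use the following equidistribution theorem \cite{CL,Yuan}. Let $Y$ be a smooth projective curve over $K$ with a finite map to $\PP^1$. Let $y_n\in Y(\overline K)$ be distinct points whose images have canonical height tending to $0$. Then their Galois orbits equidistribute on the Berkovich curve $Y^{\mathrm{an}}_{\C_v}$. The limit $\mu_Y$ is the normalized measure attached to the pull-back of the canonically metrized $\cO(1)$, so it is invariant under the automorphisms of $Y$ over $\PP^1$. If $Y$ is not geometrically connected, one applies the theorem over its field of constants and averages over conjugates.

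\subsection{A place of negative Lyapunov exponent}

\begin{lemma}\label{lem:place}
After extending $K$, conjugating $f$ and passing to an iterate, there is a finite place $v$ with the following properties.
\begin{enumerate}
\item[(a)] The reduction $\bar f$ of $f$ at $v$ is non-constant and inseparable. (It may have degree less than $d$.)
\item[(b)] For every complete algebraically closed extension $C$ of $K_v$ and every $x\in\PP^1(C)$,
\[
\frac1d\sum_{f(y)=x}\log\|f'(y)\|\le-2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a homogeneous lift of $f$. Choose lifts $\tilde c\in K^2$ of the critical points, counted with multiplicity, so that $\det DF(\tilde x)=\prod_c\tilde x\wedge\tilde c$. At each place let $\mathcal G_v$ be the escape rate of $F$. The function $u_v(x)=\mathcal G_v(\tilde x)-\log\|\tilde x\|_v$ is bounded. The Arakelov--Green function
\[
g_v(x,y)=-\log|\tilde x\wedge\tilde y|_v+\mathcal G_v(\tilde x)+\mathcal G_v(\tilde y)-\frac{\log|\Res F|_v}{d(d-1)}
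\]
is bounded below, has $\mu_v$-mean zero in each variable, and satisfies $\sum_{f(z)=x}g_v(z,y)=g_v(x,f(y))$; see \cite[Chapter 10]{BR}. From $\|f'(x)\|=|d|^{-1}|\det DF(\tilde x)|\,\|\tilde x\|^2\|F(\tilde x)\|^{-2}$ we obtain
\begin{equation}\label{eq:lyap}
\log\|f'(x)\|_v=\chi_v-\sum_cg_v(x,c)+2u_v(f(x))-2u_v(x),
\end{equation}
where $\chi_v=-\log|d|_v+\sum_c\mathcal G_v(\tilde c)-\frac2d\log|\Res F|_v$. Integrating shows that $\chi_v$ is the Lyapunov exponent $\int\log\|f'\|\,d\mu_v$; this is DeMarco's formula \cite{DeM}.

By the product formula, the weighted sum of the $\chi_v$ is the sum of the canonical heights of the critical points, which is $0$. At archimedean places $\chi_v\ge\frac12\log d$. So $\chi_v<0$ at some finite place $v$.

The function $\log\|f'\|$ is upper semicontinuous on the Berkovich line. By equidistribution, all but finitely many cycles therefore have a Galois conjugate that is attracting at $v$. So there are infinitely many attracting cycles in $\PP^1(\C_v)$.

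By Rivera-Letelier \cite[Th\'eor\`eme 2 and \S4]{RL} (see also \cite[Chapter 9]{Ben}), the components of the immediate basin are rational open discs for all but at most $d-1$ attracting cycles. At most $2d-2$ cycles attract a critical point. Choose a cycle outside both finite sets. After iterating and conjugating over $\overline K$, the map $f$ sends the open unit disc onto itself, with degree at least $2$ and without critical points. So $\bar f$ is non-constant and ramified at $0$. If $\bar f'$ were non-zero, then $f'$ would vanish in the disc by Weierstrass preparation. This proves (a), which persists under iteration.

Finally, sum \eqref{eq:lyap} along orbits. There is a constant $C_0$, independent of $k$, $C$ and $x$, such that
\[
d^{-k}\sum_{f^k(y)=x}\log\|(f^k)'(y)\|\le k\chi_v-\sum_{j=1}^kd^{-j}\sum_cg_v(x,f^j(c))+O(1)\le k\chi_v+C_0.
\]
So (b) holds for a large iterate.
\end{proof}

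We fix such a place $v$, of residue characteristic $p$.

\subsection{Differentials}
Let $E$ be the completion of the maximal unramified extension of $K_v$, with uniformizer $\varpi$. We fix embeddings $\overline K\subseteq\overline E\subseteq\C_v$. Every finite extension $L/E$ is totally ramified. If $\pi$ is a uniformizer of $L$ with minimal polynomial $\Phi$, we put $\dd(L)=|\Phi'(\pi)|$, the absolute value of the different. We define $\dd(L'/L)$ in the same way, so that $\dd(L')=\dd(L'/L)\dd(L)$.

\begin{lemma}\label{lem:taylor}
Let $B\in\cO_E[T]$ have degree at most $[L:E]$. Then $|B'(\pi)|$ is the largest absolute value of a term of $B'(\pi)$. Moreover, if $z\in\C_v$ and $|z|\le r<1$, then
\[
|B(\pi+z)-B(\pi)|\le\kappa(r)|B'(\pi)|,\qquad\text{where }\kappa(r)=|\varpi|^{-1}\max_{j\ge1}r^j/|j|.
\]
\end{lemma}

\begin{proof}
The non-zero terms have distinct absolute values. In particular the Gauss norm of $B'$ is at most $|B'(\pi)|/|\varpi|$. The $j$-th Taylor coefficient of $B$ at $\pi$ is $1/j$ times the $(j-1)$-th Taylor coefficient of $B'$, and the inequality follows.
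\end{proof}

The module $\Omega_{\cO_L/\cO_E}\cong\cO_L/\Phi'(\pi)$ is generated by $d\pi$. For $L\subseteq L'$, the map $\Omega_{\cO_L/\cO_E}\otimes\cO_{L'}\to\Omega_{\cO_{L'}/\cO_E}$ is injective, by transitivity of the different. For $x\in\cO_{\overline E}$ we may thus define $\delta(x)\ge1$ by requiring that the annihilator of $dx$ be $\{a:|a|\le1/\delta(x)\}$. Concretely, write $x=A(\pi)$ with $L=E(x)$, $A\in\cO_E[T]$ and $\deg A<[L:E]$. Then
\begin{equation}\label{eq:delta}
\delta(x)\,\dd(E(x))=\max\{|A'(\pi)|,\dd(E(x))\}\le1.
\end{equation}
Setting $\delta(1/x)=\delta(x)$ extends $\delta$ to a $\PGL_2(\cO_E)$-invariant function on $\PP^1(\overline E)$.

\begin{lemma}\label{lem:chain}
There is $C_f\ge1$ such that $\delta(x)=\delta(f(x))/\|f'(x)\|$ whenever $\delta(f(x))>C_f$.
\end{lemma}

\begin{proof}
After inversions in the source and target, $x$ and $f(x)$ are integral. Write $f=P/Q$ with $P,Q\in\cO_E[X]$ coprime. Then $|Q(x)|\ge|P(x)|$, so $|Q(x)|$ is bounded below by the absolute value $c$ of the homogeneous resultant. We have $Q(x)^2\,d(f(x))=(P'Q-PQ')(x)\,dx$. Comparing annihilators gives the claim with $C_f=c^{-2}$.
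\end{proof}

\subsection{Growth along backward orbits}

\begin{lemma}\label{lem:start}
The function $\delta$ is unbounded on $f^{-\infty}(\alpha)$.
\end{lemma}

\begin{proof}
Put $r(x)=\dist(x,\PP^1(E))$, which is less than $1$ for all $x\in\PP^1(\overline E)$.

\emph{Step 1: the supremum of $r$ on $f^{-\infty}(\alpha)$ is $1$.} Otherwise there is $r_0<1$ such that, in each residue class, the backward orbit lies in a single closed disc of radius $r_0$. The Gauss point is a repelling fixed point. So it lies in the Julia set, and hence in the closure of the backward orbit. The backward orbit therefore meets infinitely many residue classes.

Let $\lambda>0$ be the value of $\|f'\|$ at the Gauss point, and fix $k$. For all but finitely many residue classes $\mathfrak a$, there is a class $\mathfrak b$ that $f^k$ maps onto $\mathfrak a$ with degree $m\ge p^k$, and on which $\|(f^k)'\|=\lambda^k$. Take a point of the backward orbit in such an $\mathfrak a$. Its $m$ preimages in $\mathfrak b$ are within $r_0$ of each other. Weierstrass preparation gives $\lambda^k\le r_0^{p^k-1}$, which is false for large $k$.

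\emph{Step 2: a Newton polygon.} Suppose that $r(x)^{d^k}>|\varpi|$. Let $\mathfrak b$ be a residue class that $\bar f^k$ maps to the class of $x$, with multiplicity $m$. Using $\PGL_2(\cO_E)$, move both classes to the open unit disc, so that $|x|=r(x)$. Write $f^k=P/Q$ over $\cO_E$, where $\bar Q$ and $\bar P$ vanish at $0$ to orders $s$ and $s+m\le d^k$. The Newton polygon of $P-xQ$ has an edge from the term of degree $s$, of absolute value $|x|$, to the term of degree $s+m$, a unit. So exactly $m$ points $y\in\mathfrak b\cap f^{-k}(x)$ satisfy $r(y)=r(x)^{1/m}$. They form a Galois-stable set over $E(x)$.

Using Steps 1 and 2, choose $x_n\in f^{-\infty}(\alpha)$ with $f(x_{n+1})=x_n$ and $r(x_{n+1})=r(x_n)^{1/m_n}$, where $m_n\ge p$ is the multiplicity of $\bar f$ at $\bar x_{n+1}$. Let $L_n=E(x_n)$, with uniformizer $\pi_n$. Then $[L_{n+1}:L_n]\le m_n$. So the positive integers $t_n$ defined by $r(x_n)=|\pi_n|^{t_n}$ do not increase. For large $n$ they are equal to a constant $t$, and $[L_{n+1}:L_n]=m_n$.

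In a coordinate with $|x_n|=r(x_n)$, write $x_n=A_n(\pi_n)$ as in \eqref{eq:delta}. The first unit coefficient of $A_n$ is that of $T^t$. Lemma \ref{lem:taylor} gives $|A_n'(\pi_n)|\ge|t\varpi|$. By \eqref{eq:delta}, it remains to prove that $\dd(L_n)\to0$.

\emph{Step 3: the different.} Fix $k$ with $p^k>t$. Let $n$ be large, put $y=x_{n+k}$, and use the notation of Step 2 with $x=x_n$. Since $[L_{n+k}:L_n]=m$, the $m$ points found there are exactly the conjugates of $y$ over $L_n$.

Consider $R(Z)=P(y+Z)-xQ(y+Z)$, which has Gauss norm $1$. Since $\bar f^k$ is a function of $X^{p^k}$, the polynomial
\[
Q(y)R(Z)=P(y+Z)Q(y)-P(y)Q(y+Z)
\]
is divisible by $Z^{p^k}$ modulo $\varpi$. Also $|Q(y)|=|y|^s\ge|\varpi|^{1/2}$. So the coefficients of $R$ of degree less than $p^k$ have absolute value at most $|\varpi|^{1/2}$. Hence $R$ has at least $p^k$ roots with $|Z|\le\theta$, where $\theta=|\varpi|^{1/(2d^k)}$. As $|y|>\theta$, there are at least $p^k$ embeddings $\sigma$ of $L_{n+k}$ over $L_n$ with $|\sigma y-y|\le\theta$.

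The polynomial $A_{n+k}(T)-y$ has exactly $t$ roots in the open unit disc. By Weierstrass preparation, each of these $\sigma\pi_{n+k}$ lies within $\theta^{1/t}$ of one of those roots. Since $p^k>t$, two of them lie within $\theta^{1/t}$ of each other. Thus $\dd(L_{n+k}/L_n)\le\theta^{1/t}<1$ for all large $n$, and $\dd(L_n)\to0$.
\end{proof}

We call $x\in\PP^1(\overline E)$ \emph{$(\rho,n)$-good} if
\[
\dist(x,\cP)\ge\rho,\qquad\dd(E(x))\le2^{-n},\qquad\delta(x)\,\dd(E(x))\ge\rho.
\]

\begin{proposition}\label{prop:good}
There are $c,\rho>0$ and distinct points $z_n\in f^{-\infty}(\alpha)$, for $n$ in an infinite set of integers, such that a proportion at least $c$ of the $\Gal(\overline K/K)$-conjugates of $z_n$ is $(\rho,n)$-good.
\end{proposition}

\begin{proof}
Start from a point $x_0\in f^{-\infty}(\alpha)$, and choose $x_{n+1}$ uniformly at random in $f^{-1}(x_n)$. The variables $Z_n=-\log\|f'(x_n)\|$ are bounded below by a constant $-C_1\le 0$. By Lemma \ref{lem:place}(b), their conditional means given the past are at least $2$. After truncating them from above at $d+(d-1)C_1$, the conditional means are still at least $1$.

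By the Azuma--Hoeffding inequality there is $M$, independent of $x_0$, such that the event
\[
\mathcal E:\qquad Z_1+\dots+Z_n\ge n\log2-M\quad\text{for all }n
\]
has probability at least $1/2$. Use Lemma \ref{lem:start} to choose $x_0$ with $\log\delta(x_0)>M+\log C_f$. On $\mathcal E$, Lemma \ref{lem:chain} gives inductively $\delta(x_n)>2^nC_f$. Hence $\dd(L_n)\le2^{-n}$, where $L_n=E(x_n)$.

The numbers $a_j=\dd(L_j/L_{j-1})$ lie in $[\,|d!\,\varpi|,1]$, since these extensions have degree at most $d$. So, on $\mathcal E$, a fixed positive proportion of the indices $j\le n$ satisfy $a_j\le2^{-1/2}$ once $n$ is large. It follows that there is $c_1>0$ such that, for infinitely many $n$, the event ``$\mathcal E$ and $a_n\le2^{-1/2}$'' has probability at least $2c_1$.

The sets $f^{-n}(x_0)$ equidistribute to $\mu_v$, which does not charge classical points \cite{FRL10}. So for some $\rho_1>0$ and all large $n$, the point $x_n$ is within $\rho_1$ of $\cP\cup\mathrm{Crit}\,f$ with probability at most $c_1$. We discard that event and show that the remaining points $x_n$ are good.

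After an inversion, $x=x_n$ is integral; write $x=A(\pi)$ as in \eqref{eq:delta}, and $f=P/Q$ over $\cO_E$. Since $a_n\le2^{-1/2}$, some embedding $\sigma\ne\mathrm{id}$ of $L_n$ over $L_{n-1}$ satisfies $|\sigma\pi-\pi|\le2^{-1/(2d)}$. We have $\sigma x\ne x$ and $f(\sigma x)=f(x)$. The integral polynomial
\[
\frac{P(X)Q(X')-P(X')Q(X)}{X-X'}
\]
vanishes at $(x,\sigma x)$ and equals $(P'Q-PQ')(x)$ at $(x,x)$. Hence
\[
|\sigma x-x|\ge|(P'Q-PQ')(x)|\ge\rho_2,
\]
where $\rho_2>0$ depends only on $f$ and $\rho_1$. Lemma \ref{lem:taylor} now gives $|A'(\pi)|\ge\rho_2/\kappa(2^{-1/(2d)})$. So $x_n$ is $(\rho,n)$-good for a fixed $\rho>0$.

If $x_0$ has level $n_0$, we have shown that a proportion at least $c=c_1d^{-n_0}$ of $f^{-n-n_0}(\alpha)$ is $(\rho,n)$-good, for infinitely many $n$. The same then holds for some Galois orbit in this set.
\end{proof}

\section{Growing different implies geometric inertia}\label{sec:inertia}

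Let $t$ be transcendental, and let $G=\Gal(\overline K(f^{-\infty}(t))/\overline K(t))$ be the geometric iterated monodromy group. It acts on the tree of preimages of $t$.

\begin{theorem}\label{thm:inertia}
There are a closed subgroup $H\subseteq G$ and an element $1\ne\tau\in G$ such that
\begin{enumerate}
\item every finite section of $H$ is a section of $G_\infty(f,\alpha)$;
\item the set $\{g\in G:g\tau g^{-1}\in H\}$ has positive Haar measure.
\end{enumerate}
\end{theorem}

Take $c$, $\rho$ and $z_n$ from Proposition \ref{prop:good}, with $\rho<1$ in $|\C_v^\times|$. After halving $c$, passing to a subsequence and possibly conjugating by $1/x$, we may count only the good conjugates that are integral.

Let $h\in\cO_{K_v}[X]$ be a primitive polynomial whose zero set is $\cP\setminus\{\infty\}$, and let $U=\mathbb A^1_K\setminus\cP$. Consider the affinoid
\[
U_\rho=\{|X|\le1,\ \dist(X,\cP)\ge\rho\}.
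\]
On it $|h|\ge\rho^{\deg h}$, so regular functions on $U$ are bounded there. Put $\rho_*=\rho^2|\varpi|$. The point of the next lemma is that $\rho_*$ does not depend on $W$.

\begin{lemma}\label{lem:section}
Let $W\to U$ be finite \'etale, and let $n$ be large in terms of $W$ and $\rho$. Let $x\in\cO_{\overline E}$ be $(\rho,n)$-good, and let $w\in W(E(x))$ lie above $x$. Then $W\to U$ has an analytic section through $w$ on the disc $|X-x|\le\rho_*$.
\end{lemma}

\begin{proof}
Let $L=E(x)$, and let $\pi$, $\Phi$, $A$ be as in \eqref{eq:delta}. For large $n$ we have $|A'(\pi)|\ge\rho$. Put $r=\rho|\varpi|$ and $\Delta=\{|T-\pi|\le r\}$. Since $r<|A'(\pi)|$ and $A$ is integral, $A$ maps $\Delta$ isomorphically onto a disc around $x$. This disc has radius at least $\rho_*$ and is contained in $U_\rho$. So it suffices to find a section of the pull-back of $W$ to $\Delta$. By Lemma \ref{lem:taylor},
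\begin{equation}\label{eq:small}
|\Phi(T)|\le\kappa(r)2^{-n}\qquad(T\in\Delta).
\end{equation}

The algebra $\mathcal B=\cO(W)$ is free over $\cO(U)$, say with basis $b_1,\dots,b_N$. Let $b_i^\vee$ be the dual basis for the trace form. In the fibre of $\mathcal B$ at $x$, the idempotent corresponding to $w$ is $\varepsilon=\sum_ib_i(w)b_i^\vee$. The $b_i$ are integral over $\cO(U)$. So the coordinates of $\varepsilon$ in the basis $b_i$ are elements of $L$, bounded in terms of $W$ and $\rho$ only. Write them as $\varpi^{-a}B_i(\pi)$, with $B_i\in\cO_E[T]$ and $a$ independent of $x$ and $n$.

Consider $\tilde\varepsilon=\varpi^{-a}\sum_iB_i(T)b_i$ in the pull-back of $\mathcal B$ to $\Delta$. Each coordinate of $\tilde\varepsilon^2-\tilde\varepsilon$ has the form $D(T)/(\varpi h(A(T)))^{a'}$, with $D\in\cO_E[T]$ and $a'$ independent of $x$ and $n$. Since $D(\pi)=0$, the polynomial $\Phi$ divides $D$ in $\cO_E[T]$. By \eqref{eq:small}, the coordinates of $\tilde\varepsilon^2-\tilde\varepsilon$ are $O(2^{-n})$ on $\Delta$. Those of $\tilde\varepsilon$, and the structure constants of $\mathcal B$, are $O(1)$.

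For large $n$, the iteration $\tilde\varepsilon\mapsto3\tilde\varepsilon^2-2\tilde\varepsilon^3$ therefore converges to an idempotent whose value at $T=\pi$ is $\varepsilon$. It has rank one at $\pi$, hence on all of $\Delta$. It defines the required section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inertia}]
\emph{Step 1: discs have monodromy.} There is $k_0$ with the following property. For every complete algebraically closed $C\supseteq\C_v$ and every $x\in U_\rho(C)$, the cover $f^{k_0}$ does not split completely over the disc $|X-x|<\rho_*$.

Indeed, an inverse branch $\psi$ of $f^k$ on this disc omits $\cP$, which has at least two points. Moving two of them to $0$ and $\infty$ makes $\psi$ a unit, so that $|\psi'|\le|\psi|/\rho_*$. Hence $\|\psi'(x)\|\le C_2/\rho_*$, where $C_2$ depends only on $\cP$. If $f^k$ splits completely, then $\|(f^k)'(y)\|\ge\rho_*/C_2$ for all $y\in f^{-k}(x)$. By Lemma \ref{lem:place}(b) and the chain rule, this bounds $k$.

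\emph{Step 2: equidistribution.} Fix $k\ge k_0$. Let $Y\to\PP^1$ be the cover with function field $K(f^{-k}(t))$, and let $\Gamma$ be its Galois group. It is \'etale over $U$. The image $G_k$ of $G$ is normal in $\Gamma$, and is the stabilizer of each geometric component of $Y$.

Choose $y_n\in Y(\overline K)$ above $z_n$. Along a subsequence, the decomposition group of $y_n$ over $K(z_n)$ is a fixed subgroup $H'\subseteq\Gamma$. It is isomorphic to $\Gal(K(f^{-k}(z_n))/K(z_n))$, so it is a section of $G_\infty(f,\alpha)$. Let $W=(Y|_U)/H'$. For every $\sigma\in\Gal(\overline K/K)$, the image of $\sigma y_n$ in $W$ is rational over $K(\sigma z_n)$.

Let $Y_\rho\subseteq Y^{\mathrm{an}}_{\C_v}$ be the preimage of $U_\rho$. Let $\mathcal Z\subseteq Y_\rho$ be the closed set defined by the inequalities
\begin{equation}\label{eq:cauchy}
\Bigl|\frac1{j!}\frac{d^j\varphi}{dX^j}\Bigr|\,\rho_*^j\le\sup_{Y_\rho}|\varphi|\qquad(\varphi\in\cO(W),\ j\ge0).
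\end{equation}
Suppose that $n$ is large and that $\sigma z_n$ is good and integral. Then $\sigma y_n\in\mathcal Z$, by Lemma \ref{lem:section} and Cauchy's inequalities. The canonical heights of the $z_n$ tend to $0$, and $\mathcal Z$ is closed. So equidistribution gives $\mu_Y(\mathcal Z)\ge c$. Since $\mu_Y$ is $\Gamma$-invariant, there is a point $\eta\in Y_\rho$ such that $g\eta\in\mathcal Z$ for a proportion at least $c$ of the elements $g\in\Gamma$.

\emph{Step 3: the element $\tau$.} Let $C$ be a complete algebraically closed extension of the completed residue field of $\eta$. Let $y\in Y(C)$ be the point defined by $\eta$, and $x$ its image in $U_\rho(C)$. Consider the preimage in $Y^{\mathrm{an}}_C$ of the disc $|X-x|<\rho_*$, and let $M\subseteq G_k$ be the stabilizer of the connected component containing $y$. By Step 1, some $\tau_k\in M$ acts non-trivially on level $k_0$.

If $g\eta\in\mathcal Z$, then by \eqref{eq:cauchy} the Taylor series at $gy$ of all $\varphi\in\cO(W)$ converge on the disc. So $W$ has a section over the disc through the image of $gy$. The component containing $gy$ maps into this section. Since $\Gamma$ acts freely on the fibre over $x$, this means that $gMg^{-1}\subseteq H'$.

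Thus $g\tau_kg^{-1}\in H'$ for a proportion at least $c$ of $\Gamma$, and hence of some coset of $G_k$. Replace $\tau_k$ by a $\Gamma$-conjugate, and put $H_k=H'\cap G_k$. Then $g\tau_kg^{-1}\in H_k$ for a proportion at least $c$ of the elements $g\in G_k$.

\emph{Step 4: the limit.} Pass to a subsequence of $k$ along which, for each $m$, the images of $\tau_k$ and $H_k$ in $G_m$ are eventually constant. The limits are an element $\tau\in G$, non-trivial on level $k_0$, and a closed subgroup $H$. Each finite quotient of $H$ is a quotient of some $H_k$, and each finite section of $H$ is a section of such a quotient. This gives (1). For each $m$ the set $\{g:g\tau g^{-1}\in H\St(m)\}$ has measure at least $c$. These sets decrease to the set in (2).
\end{proof}

\section{Non-special implies micro-supported monodromy}\label{sec:monodromy}

Let $\kk$ be algebraically closed, of characteristic $0$ or greater than $d$, and let $f\in\kk(x)$ be PCF of degree $d$. We write $e_f(x)$ for the local degree. We call $f$ \emph{parabolic} if there is a function $\nu\colon\PP^1(\kk)\to\Z_{\ge1}\cup\{\infty\}$, equal to $1$ outside $\cP$ and infinite exactly at the exceptional points, such that
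\[
\nu(f(x))=e_f(x)\nu(x)\qquad\text{for all }x.
\]
In characteristic $0$, parabolic maps are special \cite[Theorem 4.1 and \S3]{Milnor}.

Let $G=\Gal(\kk(f^{-\infty}(t))/\kk(t))$. It acts transitively on the space $X$ of ends $\xi=(\xi_n)$ of the tree of preimages of $t$. Its order is prime to the characteristic, so all ramification is tame.

\begin{theorem}\label{thm:monodromy}
If $f$ is not parabolic, then $G$ has a micro-supported action.
\end{theorem}

\subsection{An inertia generator}
For non-exceptional $w$, consider the non-empty set
\[
\Lambda(w)=\{e_{f^n}(y):n\ge0,\ y\in f^{-n}(w)\setminus\cP\}.
\]
We have $e_f(w)\Lambda(w)\subseteq\Lambda(f(w))$, and $\Lambda(w)=\{1\}$ for $w\notin\cP$. If $\Lambda(z)$ were a singleton for every non-exceptional periodic $z\in\cP$, then every $\Lambda(w)$ would be a singleton, and $f$ would be parabolic. So there is a non-exceptional periodic $z\in\cP$ with $\#\Lambda(z)\ge2$. Passing to an iterate, which changes neither $G$ nor $\Lambda(z)$, we assume that $z$ is fixed. Put $q=e_f(z)$, which is less than $\deg f$; we continue to write $d$ for $\deg f$.

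Fix a place of $\kk(f^{-\infty}(t))$ above $t=z$, and a topological generator $\gamma$ of its inertia group. Taking values at this place identifies the $\gamma$-orbits on level $n$ with the points $y\in f^{-n}(z)$. The orbit corresponding to $y$ has length $e_{f^n}(y)$. Let $B_n$ be the orbit corresponding to $y=z$, and let $B=\{\xi:\xi_n\in B_n\text{ for all }n\}$. Fix $\omega\in B$. If $q=1$, then $B=\{\omega\}$.

If $\xi\notin B$, the value of $\xi_n$ lies outside $\cP$ for large $n$. So the length $e(\xi)$ of the $\gamma$-orbit of $\xi$ is finite, and is the orbit length of $\xi_n$ for large $n$. The function $e$ is locally constant on $X\setminus B$. On $[\omega_m]\setminus B$ it takes all the values in $q^m\Lambda(z)$. In particular,
\begin{equation}\label{eq:nonconstant}
e\text{ is non-constant on }V\setminus B,\text{ for every neighbourhood }V\text{ of }\omega.
\end{equation}

We say that a subgroup $A\subseteq G$ has property $(\star)$ if there is an open set $O\subseteq X$ with $\omega\in\overline O$ such that, for every finite $S\subseteq O$, some $g\in A$ is trivial near $S$ but not trivial on any neighbourhood of $\omega$.

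The group $G$ has property $(\star)$. If $q=1$, take $a=\min\Lambda(z)$, $O=e^{-1}(a)$ and $g=\gamma^a$. If $q\ge2$, take $O=X\setminus B$ and $g=\gamma^j$, where $j\geq 1$ is a common multiple of the values of $e$ on $S$. This element moves $\omega$.

\subsection{Orbits of locally normal subgroups}
An orbit of a closed subgroup on $X$ is open as soon as it has positive measure. Indeed, by homogeneity, the corresponding subtree then has full branching from some level on.

\begin{lemma}\label{lem:pairs}
If the orbit $G_\omega\eta$ is not open, then $\eta\in B$.
\end{lemma}

\begin{proof}
Let $\cO=G\cdot(\omega,\eta)\subseteq X^2$, and let $\cO_n$ be its image at level $n$. Then $\#\cO_n=r_nd^n$, where $r_n=\#G_{\omega_n}\eta_n$. The numbers $r_n/d^n$ decrease to the measure of $G_\omega\eta$, which is $0$.

The field $\kk(\omega_n,\eta_n)$ has degree $r_n$ over both $\kk(\omega_n)$ and $\kk(\eta_n)$. So its genus is at most $(r_n-1)^2$. By Riemann--Hurwitz, it has at most $2r_n^2$ places ramified over either of these subfields. Its places above $t=z$ correspond to the $\gamma$-orbits in $\cO_n$.

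Suppose that $\eta\notin B$. The first projection $\cO\to X$ is open. So by \eqref{eq:nonconstant} there is a non-empty open subset of $\cO$ on which the function $(e,e)$ takes a constant value $(a,b)$, with $a\ne b$. For large $n$, a fixed positive proportion of $\cO_n$ then consists of pairs whose coordinates have $\gamma$-orbits of lengths $a$ and $b$. The orbit of such a pair has length $\mathrm{lcm}(a,b)>\min(a,b)$. It therefore gives a place ramified over one of the two subfields. Hence $r_nd^n=O(r_n^2)$, contradicting $r_n/d^n\to0$.
\end{proof}

We call a closed subgroup $N\subseteq G$ \emph{locally normal} if it is normalized by some $\St(m)$.

\begin{lemma}\label{lem:orbits}
Every orbit of a locally normal subgroup $N$ is open or a single point.
\end{lemma}

\begin{proof}
By transitivity it suffices to consider $N\omega$. Suppose that it is not open, and let $\St(m)$ normalize $N$. For $\eta\in N\omega$ we have $\St(m)_\omega\,\eta\subseteq N\omega$. So $G_\omega\eta$ is not open. By Lemma \ref{lem:pairs}, applied to each point of this orbit, $G_\omega N\omega\subseteq B$. If $q=1$ we are done.

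Let $q\ge2$ and $\eta\in N\omega$, and keep the notation $\cO_n$, $r_n$ of the previous proof. For large $n$ we have $[\omega_n]\subseteq\St(m)\omega$, and so $G_{\omega_n}=G_\omega\St(m)_{\omega_n}$. It follows that
\[
G_{\omega_n}\eta_n\subseteq G_\omega N\omega_n\subseteq B_n.
\]
Applying powers of $\gamma$, every pair in $\cO_n$ with first coordinate in $B_n$ has second coordinate in $B_n$. The converse holds too, since each condition is satisfied by $r_nq^n$ pairs.

Conjugate so that $z=\infty$ and $f=x^q(1+O(1/x))$. We have shown that the functions $\omega_n$ and $\eta_n$ have the same poles. The orders agree because $f^n(\omega_n)=f^n(\eta_n)$. The same holds for $f(\omega_n)=\omega_{n-1}$ and $f(\eta_n)=\eta_{n-1}$. Let $Q$ be the denominator of $f$. It has degree $d-q\ge1$ and divisor $f^*[\infty]-d[\infty]$. Therefore $Q(\eta_n)/Q(\omega_n)$ is constant.

Let $\phi=x+O(1)\in\kk((1/x))$ be the B\"ottcher coordinate, so that $\phi\circ f=\phi^q$. In the completion at our place, $\phi(\eta_n)=\zeta_n\phi(\omega_n)$, where $\zeta_n^{q^n}=1$ and $\zeta_{n+1}^q=\zeta_n$. If $\eta\ne\omega$, the orders of the $\zeta_n$ tend to infinity.

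Write $Q=\phi^{d-q}\,b(1/\phi)$, with $b\in\kk[[s]]^\times$. The constancy of $Q(\eta_n)/Q(\omega_n)$ gives $b(\zeta_n^{-1}s)=b(s)$ for all large $n$. So $b$ is constant, and $Q\circ f$ is a constant multiple of $Q^q$. This is impossible, because $Q\circ f$ has a pole at each zero of $Q$. Hence $\eta=\omega$.
\end{proof}

\subsection{Intersecting supports}
For locally normal $N$, let $\supp N$ be the set of points moved by $N$. It is invariant under some $\St(m)$, so it is clopen. By Lemma \ref{lem:orbits}, it does not change when $N$ is replaced by an open subgroup.

\begin{lemma}\label{lem:meet}
If $N$ and $N'$ are locally normal, then $\supp(N\cap N')=\supp N\cap\supp N'$.
\end{lemma}

\begin{proof}
Suppose that subgroups $A$ and $A'$ normalize each other, that $A$ has property $(\star)$ with respect to $O$, and that $A'\omega$ is open. We claim that $A\cap A'$ has property $(\star)$.

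Choose $h\in A'$ with $h\omega\in O$. The open set $O'=O\cap h^{-1}O$ has $\omega$ in its closure. For finite $S\subseteq O'$, choose $g\in A$ that is trivial near $S\cup hS\cup\{h\omega\}$ but not near $\omega$. Then $g\cdot h^{-1}g^{-1}h\in A\cap A'$ is trivial near $S$ and agrees with $g$ near $\omega$. This proves the claim.

By transitivity, it suffices to show that $N\cap N'$ moves $\omega$ if both $N$ and $N'$ do. Let $\St(m)$ normalize both groups, and replace them by their intersections with $\St(m)$. By Lemma \ref{lem:orbits} and the claim, the groups $\St(m)$, $N$ and $N\cap N'$ successively have property $(\star)$. Since $\supp(N\cap N')$ is closed, it contains $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
For $\xi\in X$, let $D(\xi)$ be the intersection of all the sets $\supp N$ containing $\xi$. By Lemma \ref{lem:meet} and compactness, these sets form a basis of neighbourhoods of $D(\xi)$. We have $gD(\xi)=D(g\xi)$ for $g\in G$.

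If $\eta\in D(\xi)$, then $D(\eta)\subseteq D(\xi)$. Equality holds, because the two compact sets are isometric. So the sets $D(\xi)$ form a $G$-invariant partition of $X$. The quotient $\Omega$ is a profinite space with a continuous action of $G$, and the images of the sets $\supp N$ form a basis of clopen sets. It remains to show that the action is faithful.

Let $O$ be as in property $(\star)$ for $G$, and let $\eta\in O$. Some element is trivial on a ball $[\eta_n]$ but not near $\omega$. The pointwise stabilizer of $[\eta_n]$ is locally normal, and its support contains $\omega$ but not $\eta$. Hence $D(\omega)\cap O=\emptyset$, and $D(\omega)$ is not a neighbourhood of $\omega$.

The kernel of the action on $\Omega$ is a closed normal subgroup whose orbit through $\omega$ lies in $D(\omega)$. By Lemma \ref{lem:orbits} it fixes $\omega$. Being normal in a transitive group, it is trivial.
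\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:wide}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:wide}]
If $f$ is not PCF, apply Theorem \ref{thm:nonpcf}. Suppose that $f$ is PCF. Since it is not special, its geometric iterated monodromy group $G$ has a micro-supported action, by Theorem \ref{thm:monodromy}. Conjugation and iteration do not change $G$. So we may make the reductions of Remark \ref{rem:reduce} and Lemma \ref{lem:place}. The subgroup $H$ given by Theorem \ref{thm:inertia} is wide, by Lemma \ref{lem:conjugates}. Its finite sections are sections of $G_\infty(f,\alpha)$, which is therefore wide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A wide group satisfies no law and has infinite rank. It is also not a section of $\GL_n(\widehat\Z)$. To see this, write a Sylow pro-$\ell$ subgroup of $\GL_n(\widehat\Z)$ as $S\times S'$. Here $S\subseteq\GL_n(\Z_\ell)$ has some finite rank $r$. The group $S'$ is a product of $\ell$-subgroups of the groups $\GL_n(\F_p)$ with $p\ne\ell$. These are monomial over $\overline\F_p$, so they have derived length at most $n$. Hence the $n$-th derived subgroup of any finite $\ell$-section is generated by $r$ elements. This fails for a product of $r+1$ finite $\ell$-groups of derived length greater than $n$.

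By Theorem \ref{thm:wide}, all the conditions in (1) and (2) therefore fail when $f$ is not special. Suppose now that $f$ is special. All the conditions are insensitive to finite extensions of $K$.

If $f=x^{\pm d}$, put $u=\alpha$. If $f=\pm T_d$, write $\alpha=u+u^{-1}$. In both cases $K_\infty(f,\alpha)$ lies in the field generated by all $(2d)^n$-th roots of $u$, for $n\ge1$. Its Galois group is a metabelian closed subgroup of $\prod_{\ell\mid2d}\GL_2(\Z_\ell)$. So all the conditions hold.

Let $f$ be a Latt\`es map. There are an elliptic curve $A$, a finite map $\lambda\colon A\to\PP^1$ and a self-map $\psi$ of $A$ of degree $d$ with $f\circ\lambda=\lambda\circ\psi$. Taking a fixed point of $\psi$ as origin makes $\psi$ an isogeny. Extend $K$ so that these data, the endomorphisms of $A$, and the points of $\lambda^{-1}(\alpha)$ are defined over it.

Then $K_\infty(f,\alpha)$ lies in the field generated by all $d^n$-division points of the points of $\lambda^{-1}(\alpha)$. Its Galois group is a closed subgroup of $\prod_{\ell\mid d}\GL_N(\Z_\ell)$ for some $N$. It is metabelian if $A$ has complex multiplication. This proves (2), and also (1) in the CM case.

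Finally, suppose that $A$ has no complex multiplication, so that $\psi=[m]$ with $|m|\ge2$. Let $a\in\lambda^{-1}(\alpha)$. Every point of $[m^n]^{-1}(a)$ has degree at most $\deg\lambda$ over $K_\infty(f,\alpha)$. So the image of $\Gal(\overline K/K_\infty(f,\alpha))$ acting on $A[m^\infty]$ has exponent dividing $j=(\deg\lambda)!$. If $w$ were a law for $G_\infty(f,\alpha)$, then $w^j$ would be a law for the image of $\Gal(\overline K/K)$ in $\GL_2(\Z_\ell)$, for $\ell\mid m$. That image is open by Serre's theorem \cite{Serre}, so it contains a non-abelian free group. Hence $G_\infty(f,\alpha)$ satisfies no law.
\end{proof}

\section{Solvable dynamical Galois groups over global function fields}\label{sec:ff}

We end with a classification under the hypotheses of \cite[Theorem 1.2]{FIP}, which treats abelian groups. A pair is \emph{constant} if it is defined over $\overline\F_p$.

\begin{theorem}\label{thm:ff}
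Let $F$ be a global function field of characteristic $p$. Let $f\in F(x)$ have degree $2\le d<p$ and a superattracting fixed point, and let $\alpha\in\PP^1(F)$ be non-exceptional. If $(f,\alpha)$ is $\overline F$-conjugate to a constant pair, or $f$ is $\overline F$-conjugate to $x^d$ or $\pm T_d$, then $G_\infty(f,\alpha)$ is virtually metabelian. In every other case it is wide.
\end{theorem}

\begin{proof}
A constant pair has a virtually procyclic group, and power and Chebyshev maps are treated as in Section \ref{sec:proof}.

Suppose that $G_\infty(f,\alpha)$ is not wide. By Theorem \ref{thm:nonpcf}, $f$ is PCF. By Ingram's rigidity theorem, a PCF map of degree less than $p$ with a superattracting fixed point is conjugate to a map over $\overline\F_p$ \cite[Corollary 5.2]{FIP}. So, after a finite extension of $F$, we may assume that $f\in\overline\F_p(x)$. If $\alpha\in\PP^1(\overline\F_p)$, the pair is constant.

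Otherwise $\alpha$ is transcendental over $\overline\F_p$, and the Galois group over $F\overline\F_p$ is an open subgroup of the geometric iterated monodromy group. By Theorem \ref{thm:monodromy} and Lemma \ref{lem:micro}, $f$ is parabolic. The function $\nu$ is infinite at the superattracting fixed point. This point is therefore exceptional, and we may assume that $f$ is a polynomial.

Riemann--Hurwitz gives $\sum_x(1-1/\nu(x))=2$. So either there is a second exceptional point, and $f$ is conjugate to $x^d$, or $\nu$ equals $2$ at two points and $1$ elsewhere on $\mathbb A^1$. In the latter case, move these two points to $\pm2$. Then $f^2-4$ is $x^2-4$ times a square. Hence $f(u+u^{-1})=y+y^{-1}$ for a rational function $y(u)$ whose zeros and poles lie in $\{0,\infty\}$. This forces $y=\pm u^{\pm d}$, and so $f=\pm T_d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abert} M. Ab\'ert, \emph{Group laws and free subgroups in topological groups}, Bull. London Math. Soc. 37 (2005), 525--534.

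\bibitem{AHM} W. Aitken, F. Hajir and C. Maire, \emph{Finitely ramified iterated extensions}, Int. Math. Res. Not. 2005, no. 14, 855--880.

\bibitem{AP} J. Andrews and C. Petsche, \emph{Abelian extensions in dynamical Galois theory}, Algebra Number Theory 14 (2020), 1981--1999.

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem{Ben} R. L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem{Bridy} A. Bridy, P. Ingram, R. Jones, J. Juul, A. Levy, M. Manes, S. Rubinstein-Salzedo and J. H. Silverman, \emph{Finite ramification for preimage fields of post-critically finite morphisms}, Math. Res. Lett. 24 (2017), 1633--1647.

\bibitem{BT} A. Bridy and T. J. Tucker, \emph{Finite index theorems for iterated Galois groups of cubic polynomials}, Math. Ann. 373 (2019), 37--72.

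\bibitem{CRW} P.-E. Caprace, C. D. Reid and G. A. Willis, \emph{Locally normal subgroups of totally disconnected groups. Part I: General theory}, Forum Math. Sigma 5 (2017), e11.

\bibitem{CL} A. Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. 595 (2006), 215--235.

\bibitem{DeM} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003), 43--73.

\bibitem{FRL10} C. Favre and J. Rivera-Letelier, \emph{Th\'eorie ergodique des fractions rationnelles sur un corps ultram\'etrique}, Proc. London Math. Soc. 100 (2010), 116--154.

\bibitem{FRL25} C. Favre and J. Rivera-Letelier, \emph{Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne}, arXiv:2504.20280.

\bibitem{Feiner} A. Feiner, \emph{Infinitely wildly ramified arboreal representations for postcritically finite polynomials with potential good reduction}, arXiv:2310.09372.

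\bibitem{FIP} A. Ferraguti, P. Ingram and C. Pagano, \emph{Abelian dynamical Galois groups over global function fields}, arXiv:2609.24920.

\bibitem{FOZ} A. Ferraguti, A. Ostafe and U. Zannier, \emph{Cyclotomic and abelian points in backward orbits of rational functions}, Adv. Math. 438 (2024), 109463.

\bibitem{FP} A. Ferraguti and C. Pagano, \emph{$K^{\mathrm{ab}}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.

\bibitem{Fon82} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.

\bibitem{Fon85} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. 81 (1985), 515--538.

\bibitem{HJ} S. Hamblen and R. Jones, \emph{Roots of unity and higher ramification in iterated extensions}, arXiv:2211.02087.

\bibitem{HLW} M. Hlushchanka, O. Lukina and D. Wardell, \emph{Profinite geometric iterated monodromy groups of postcritically finite polynomials in degree 3}, arXiv:2507.05033.

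\bibitem{JSX} Z. Ji, J. Song and J. Xie, \emph{Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.

\bibitem{LP} C. Leung and C. Petsche, \emph{The Minkowski dimension of the image of an arboreal Galois representation}, arXiv:2512.18825.

\bibitem{Milnor} J. Milnor, \emph{On Latt\`es maps}, in Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{Pagano} C. Pagano, \emph{The size of arboreal images, I: exponential lower bounds for PCF and unicritical polynomials}, arXiv:2104.11175.

\bibitem{Pink} R. Pink, \emph{Profinite iterated monodromy groups arising from quadratic polynomials}, arXiv:1307.5678.

\bibitem{RL} J. Rivera-Letelier, \emph{Dynamique des fonctions rationnelles sur des corps locaux}, Ast\'erisque 287 (2003), 147--230.

\bibitem{Serre} J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem{Yuan} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008), 603--649.

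\bibitem{Zheng} T. Zheng, \emph{On rigid stabilizers and invariant random subgroups of groups of homeomorphisms}, arXiv:1901.04428.

\end{thebibliography}

\end{document}
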